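\documentclass{amsart}
\usepackage{amssymb}

\newcommand\RR{\mathbb{R}}
\newcommand\sphere{\mathbb{S}}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\cW{\mathcal W}
\newcommand\sx{\mathsf x}
\newcommand\sk{\mathsf k}
\newcommand\ac{\mathrm{ac}}
\newcommand\li{\mathrm{li}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dv{\operatorname{div}}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}
\newcommand\Op{\operatorname{Op}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
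\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}

\begin{document}

\title[Naked singularities without symmetry]
{Finite codimensional stability of the Ori--Piran naked singularity without
symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The self-similar naked singularity of Ori and Piran, for the Einstein--Euler
equations with $p=\ep\rho$ and $\ep$ small, is shown to form from a finite
codimensional manifold of regular initial data, with no symmetry assumption.
The solutions approach the self-similar one at the singular point, uniformly
up to a Cauchy horizon which issues from that point. Full stability fails: an
arbitrarily small smooth rotation destroys the self-similar behavior.
\end{abstract}

\maketitle

\section{Introduction}

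This paper concerns the stability of self-similar gravitational collapse under
perturbations with no symmetry. The equations are those of a self-gravitating
perfect fluid in $3+1$ dimensions,
\begin{equation}\label{eq:EE}
\Ric(g)-\tfrac12(\tr_g\Ric(g))g
=8\pi\big((1+\ep)\rho\,u^\flat\otimes u^\flat+\ep\rho\,g\big),
\quad g(u,u)=-1,
\end{equation}
with density $\rho>0$ and pressure $\ep\rho$, $0<\ep<1$. For small $\ep$, Ori
and Piran \cite{OP} found numerically a spherically symmetric, self-similar
solution in which smooth data collapse to a point of infinite density from
which light escapes. Its existence was proved by Guo, Had\v zi\'c and Jang
\cite{GHJ}.

We place the singular point at the origin of $\RR_t\times\RR^3_x$ and set
$$
V=t\pa_t+x\cdot\pa_x,\quad \ell=(t^2+|x|^2)^{1/2}.
$$
In $t<0$ we also use the similarity coordinates
$$
s=-\log|t|,\quad y=x/|t|.
$$
Only the following features of the background will matter.

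\begin{Def}\label{def:collapse}
A \emph{non-trapping collapse} is a smooth, spherically symmetric solution
$(g_0,\rho_0,u_0)$ of \eqref{eq:EE} on a cone $\cO=\{t<c_1|x|\}$, $c_1>0$,
with these properties.
\begin{enumerate}
\item[(a)] With $\nu=\frac{1+\ep}{1-\ep}$,
$$
\cL_Vg_0=2\nu g_0,\quad V\rho_0=-2\nu\rho_0,\quad
\rho_0^{\ep/(1+\ep)}u_0^\flat=-dt.
$$
\item[(b)] Let $r$ be the area radius and
$g_\ac=g_0+(1-\ep)u_0^\flat\otimes u_0^\flat$ the acoustic metric. In $t<0$,
$y\ne0$, we have $u_0|y|>0$, and each of the functions
$$
F_\li=-r^{-2}g_0(V,V),\quad F_\ac=-r^{-2}g_\ac(V,V)
$$
of $|y|$ has negative derivative wherever it is non-negative.
\item[(c)] $V$ is null on a cone $t=c_0|x|$ with $0<c_0<c_1$. We take $c_0$
minimal.
\end{enumerate}
\end{Def}

Proposition~\ref{prop:OP} below shows that \emph{for all small $\ep>0$ the
Ori--Piran solution is a non-trapping collapse}. From now on a non-trapping
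collapse is fixed.

The vector field $V$ is timelike on the past axis and spacelike at $t=0$, for
both metrics. So $F_\ac$ and $F_\li$ each have exactly one zero,
$y_\ac<y_\li$. These give the backward sound and light cones of the origin,
while $t=c_0|x|$ is the Cauchy horizon. If the origin is blown up, the three
cones become disjoint characteristic hypersurfaces transversal to the front
face $\ell=0$. In $t<0$ this blow-up is the exponential compactification of
the time $s$, and the two backward cones behave like cosmological horizons.

Another triple $(g,\rho,u)$ is compared with the background through the
scale-free quantities
\begin{equation}\label{eq:Z}
Z=\big(\phi,\ \ell\pa\phi,\ \log(\rho/\rho_0),\ \ell^{1-\nu}u^\top\big),
\quad \phi=\ell^{2-2\nu}(g-g_0).
\end{equation}
Here $u^\top$ is the pull-back of $u^\flat$ to the level sets of $t$, and
components are taken in the coordinates $(t,x)$. In the wave map gauge relative
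to $g_0$, \eqref{eq:EE} becomes a symmetric hyperbolic system for $Z$, the
\emph{reduced system} \eqref{eq:reduced}. We extend it, together with the
background, to $\RR^4\setminus\{0\}$.

Data are posed at $t=-1$ on the closed ball $B$ of radius $Y>y_\li$. Let
$\cD^K$, $K\ge4$, be the set of solutions
$$
d=(\gamma,\sk,\rho,u^\top)\in H^{K+1}\times H^K\times H^K\times H^K
$$
of the constraint equations on $B$ near the background data $d_0$; $\gamma$ is
the induced metric and $\sk$ the second fundamental form. No symmetry or
boundary condition is imposed. This is a Hilbert manifold, by
Lemma~\ref{lemma:constraints}. By a \emph{Lipschitz submanifold of finite
codimension} we mean the graph, in a chart at $d_0$, of a Lipschitz map from a
ball in a closed subspace into a finite dimensional complement.

The first result gives the asymptotics in the solid cone
$$
\cK=\{-1\le t<0,\ |x|\le Y|t|\}=[0,\infty)_s\times B_y.
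$$

\begin{thm}\label{thm:cone}
For every $\alpha$ and $k$ there are $K$ and a Lipschitz submanifold
$\cS\subset\cD^K$ of finite codimension, which contains $d_0$ and in which
smooth data are dense, such that each $d\in\cS$ is induced by a solution of
\eqref{eq:EE} on $\cK$, in the wave map gauge, with
\begin{equation}\label{eq:cone-decay}
\|Z(s)\|_{H^k(B)}\le\delta e^{-\alpha s},\quad s\ge0,
\end{equation}
where $\delta=C\|d-d_0\|$.
\end{thm}

Decay which is fast enough can be carried along the rest of the front face, and
in particular across the Cauchy horizon.

\begin{prop}\label{prop:propagation}
Given $N$ and $t_1>0$, there are $\alpha$ and $k$ such that any solution of the
reduced system on $\cK$ satisfying \eqref{eq:cone-decay}, with $\delta$ small,
extends to a $C^N$ solution on $\{-1\le t\le t_1\}\setminus\{0\}$, supported in
a fixed bounded set, with
\begin{equation}\label{eq:global-decay}
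|(\ell\pa)^jZ|\le C\delta\ell^N,\quad j\le N.
\end{equation}
\end{prop}

Together these give the main theorem.

\begin{thm}\label{thm:main}
Let $N\ge4$, $R_0>0$ and $0<c_-<c_0<c_+<c_1$, and let $Y$ be sufficiently
large. There are $K$ and a Lipschitz submanifold $\cS\subset\cD^K$ of finite
codimension, which contains $d_0$ and in which smooth data are dense, with the
following property. Each $d\in\cS$ is induced by a $C^N$ triple $(g,\rho,u)$ on
$$
\tilde M=\{-1\le t\le c_1R_0\}\setminus\{0\}
$$
which solves \eqref{eq:EE} on the domain of dependence $\cU$ of
$\{-1\}\times B$ in $(\tilde M,g)$, and:
\begin{enumerate}
\item[(i)] The estimate \eqref{eq:global-decay} holds with
$\delta=\|d-d_0\|$. The axis $\{x=0,\ t<0\}$ is a timelike curve of finite
length along which $\rho$ and $\Ric_{ij}\Ric^{ij}$ tend to infinity.
\item[(ii)] Within $\tilde M\cap\{|x|\le R_0\}$,
$$
\{t\le c_-|x|\}\subset\cU\subset\{t<c_+|x|\}.
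$$
So $\cU$ has a Cauchy horizon between these cones, across which $g$ is $C^N$.
\item[(iii)] Every point of this horizon in $|x|\le R_0$ lies on a null
geodesic issuing from the origin, and has the whole axis in its chronological
past.
\end{enumerate}
\end{thm}

Thus finitely many conditions on the data suffice for a naked singularity to
form, and to be visible out to a prescribed distance. Some conditions are
necessary.

\begin{thm}\label{thm:rotation}
Suppose $\ep<1/9$. There are $\delta_1>0$ and, for each $K\ge4$, an open subset
of $\cD^K$ containing smooth data arbitrarily $C^\infty$-close to $d_0$, with
the following property. No region of a globally hyperbolic development of these
data can be identified with a cone $\{t_0\le t<0,\ |x|\le|t|\}$ so that
$|Z|+|\ell\pa Z|\le\delta_1$.
\end{thm}

\begin{rem}\label{rem:scope}
The manifold $\cS$ contains smooth data with non-zero vorticity; see the end of
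Section~\ref{section:asymptotics}. We do not compute its codimension, which may
increase with $N$. The results are local in space. They apply to any complete
data set containing such a ball, but nothing is claimed about null infinity.
The extension beyond the horizon is not claimed to solve \eqref{eq:EE}, and the
eventual fate of the solutions in Theorem~\ref{thm:rotation} is not determined.
\end{rem}

\begin{rem}
The computations of Harada and Maeda \cite{HM} indicate that the Ori--Piran
solution is an attractor within spherical symmetry. Guo, Had\v zi\'c, Jang and
Schrecker \cite{GHJS} proved radial stability of its Newtonian limit, the
Larson--Penston solution; their computer-assisted spectral analysis is not used
here. Outside symmetry, the closest result is that of Li, Li and Zhu
\cite{LLZ}, who prove instability under gravitational perturbations which are
small in a H\"older norm $C^{1,a}$. Theorem~\ref{thm:main} shows that in a
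sufficiently regular topology there are only finitely many obstructions. We
know of no earlier nonlinear stability theorem, in finite codimension or
otherwise, for a naked singularity of a fluid with pressure without symmetry.
The threshold $1/9$ in Theorem~\ref{thm:rotation} comes from Gundlach's linear
analysis \cite{Gu}.
\end{rem}

For other matter models, Christodoulou found naked singularities for spherical
dust \cite{Ch84} and for a spherical scalar field \cite{Ch94}, and showed that
the latter are unstable \cite{Ch99}. Singh and Zheng \cite{SZ,Zh} proved that
they are stable, in spherical symmetry, in a topology adapted to their limited
regularity. The vacuum examples of Rodnianski and Shlapentokh-Rothman
\cite{RSR} are not spherically symmetric, and also have limited regularity.

Our method comes from the work of Melrose, S\'a Barreto and Vasy \cite{MSV} on
linear waves on de Sitter--Schwarzschild space. They compactify time
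exponentially, so that the equation is tangent to the new boundary and extends
smoothly across the horizons, and they read off the asymptotics from the poles
of the Mellin transform. They need a thin strip containing one pole. We need an
arbitrarily wide strip, which, as in Vasy \cite{Va}, is available in high
Sobolev spaces because of the red-shift at the horizons (compare \cite{DR}).
Removing the finitely many poles in it gives decay so fast that crude energy
estimates handle both the quasilinear terms and the blue-shift at the Cauchy
horizon. Poles which violate the constraints need no attention, since we work
on the constraint manifold. This replaces the constraint damping of Hintz and
Vasy \cite{HV}.

Semigroups in similarity coordinates were used by Donninger \cite{Do} for wave
maps. The topological selection of the unstable coordinates follows the work of
Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} on Newtonian implosion,
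extended to non-radial flows in \cite{CGSS}.

Section~\ref{section:geometry} treats the background, the reduced system, its
bicharacteristics and the constraints. The linear theory is in
Section~\ref{section:resolvent}, and the results stated above are proved in
Section~\ref{section:asymptotics}.

\section{Geometry}\label{section:geometry}

\subsection{Minkowski space}
The flat case shows what to expect. In similarity coordinates
$$
t^{-2}(-dt^2+|dx|^2)=-ds^2+|dy-y\,ds|^2,
$$
which is the de Sitter metric, with horizon $|y|=1$. A covector which is
constant in $(t,x)$ has $dy$-components of size $e^{-s}$; this is the
red-shift. The expansion of a smooth wave as $s\to\infty$ is its Taylor series
at the origin. Hence finitely many linear conditions on the data make the wave
$O(\ell^N)$, and it then vanishes to this order in every direction, including
along the future light cone. We shall see that the last two statements survive
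when the origin is singular.

\subsection{The Ori--Piran solution}
The notation introduced in this subsection is not used elsewhere. Put
$\beta=2\ep/(1-\ep)$. In \cite{GHJ} the solution is first constructed in
comoving coordinates, in $\tau<0$:
$$
g_0=-e^{2\mu}d\tau^2+e^{2\lambda}dR^2+r^2d\omega^2,\quad
u_0=e^{-\mu}\pa_\tau,
$$
with homothety $\tau\pa_\tau+R\pa_R$. It is described by two functions $D>0$
and $W$ of $\sx=r/(\sqrt\ep|\tau|)\in[0,\infty)$, where
\begin{equation}\label{eq:DW}
\rho_0=\frac{D^{1+\beta}}{2\pi\tau^2},\quad
e^\mu=\frac{D^{-\beta/2}}{1+\ep},\quad
\frac{R\pa_Rr}{r}=\frac{W+\ep}{1+\ep}.
\end{equation}
Set
$$
P=\frac{|\tau|e^\mu}r,\quad Q=\frac{Re^\lambda}r,\quad
M^2=\frac{Q^2}{\ep P^2},\quad S=-\frac{\sx D'}{(1-\ep)D}.
$$
The equations of \cite[Section~2.1]{GHJ} then read
\begin{gather}
\sx W'=1-3W+(1+\ep)WS,\quad (1-M^2)S=\frac{2M^2(D-W)}{W+\ep},\label{eq:ODE}\\
M^2=\frac{\sx^2(W+\ep)^2}{H},\quad
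H=D^{-\beta}+\ep\sx^2\big((1-W)^2-4DW\big).\label{eq:Mach}
\end{gather}
The function called $B$ there is $(1-M^2)H$.

\begin{thm*}[{\cite[Theorem~1.1 and Section~2]{GHJ}}]
There is $\delta_0>0$ such that for all small $\ep>0$ there is a real analytic
solution of this form, regular at the center, with $W(0)=\frac13$ and with a
single sonic point $\sx_*\in[2+\delta_0,3]$. It satisfies
$$
M<1,\ D>W,\ W\le\frac1{2-2\beta}\ \text{ on }(0,\sx_*);\qquad
M>1,\ D<W\ \text{ on }(\sx_*,\infty).
$$
It continues analytically across $\sx=\infty$, as a self-similar solution with
$\rho_0>0$, to a region containing an outgoing null cone tangent to the
homothety.
\end{thm*}

The upper bound for $W$ is expressed in \cite[Section~2.2]{GHJ} as the
invariance of the set $W>1/(2-2\beta)$ to the left of the sonic point.

\begin{prop}\label{prop:OP}
For small $\ep>0$ this solution is a non-trapping collapse.
\end{prop}

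\begin{proof}
A spherically symmetric flow is irrotational, so
$-\rho_0^{\ep/(1+\ep)}u_0^\flat$ is closed. By \eqref{eq:DW} it has a primitive
$t$ which is a negative multiple of $|\tau|^{1/\nu}$ in $\tau<0$. The orbits of
the homothety and the rotations are parametrized by an interval. Choose a
radial function $|x|$ of the same homogeneity as $t$, equal to $|t|\sx$ near
the axis and to $r^{1/\nu}$ near $t=0$, such that $t/|x|$ is a coordinate on
the interior of this interval. Then $V$ is $\nu$ times the homothety, (a) and
(c) hold, and $|y|$ is an increasing function of $\sx$. It remains to prove
(b). Constants below are independent of $\ep$.

By \eqref{eq:ODE}, $S\ge0$. So $D$ decreases, and
\begin{equation}\label{eq:monotone}
\big(\sx^3(W-\tfrac13)\big)'=(1+\ep)\sx^2WS
\end{equation}
shows that $W\ge\frac13$. Since
$|\tau|\pa_\tau\log\sx=(W+\ep)/(1+\ep)$, we get $u_0|y|>0$. At $\sx_*$ we have
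$D=W$ and $M=1$, so
\begin{equation}\label{eq:sonic}
D(\sx_*)=W(\sx_*)=\sx_*^{-1}+O(\ep)<\tfrac12.
\end{equation}

On $(0,\sx_*)$ we have $(1-M^2)H\le D^{-\beta}$, and hence
$S\ge\frac13\sx^2D^{1+\beta}$ wherever $D\ge2$. The first equation in
\eqref{eq:ODE} bounds $\int_{\sx/2}^\sx S\,d\sx/\sx$ by a constant. As $D$
decreases, it follows that
\begin{equation}\label{eq:inner}
\sx^2D^{1+\beta}\le C,\quad H=D^{-\beta}(1+O(\ep)),\quad M^2D\le C
\quad\text{on }(0,\sx_*].
\end{equation}

The continuity equation says that $\rho_0^{1/(1+\ep)}r^2e^\lambda$ is
independent of $\tau$. With \eqref{eq:DW} this gives
$$
\frac{\sx P'}P=-1+\ep S,\qquad \frac{\sx Q'}Q=\frac{1-3W}{W+\ep}+S.
$$
Now $F_\li=\nu^2(P^2-Q^2)$ and $F_\ac=\nu^2(\ep P^2-Q^2)$. Using
\eqref{eq:ODE} in the first case,
\begin{align}
\frac{\sx F_\li'}{2\nu^2P^2}&=-1+\ep M^2\,\frac{W+2D-1}{W+\ep},
\label{eq:light}\\
\frac{\sx F_\ac'}{2\nu^2\ep P^2}&=-1+(\ep-M^2)S+M^2\,\frac{3W-1}{W+\ep}.
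\label{eq:sound}
\end{align}
For $\sx\le\sx_*$, \eqref{eq:light} is $-1+O(\ep)$ by \eqref{eq:inner}. If
$\sx>\sx_*$ and $F_\li\ge0$, then $D<\frac12$ and $\ep M^2\le1$, so it is again
negative.

The condition $F_\ac\ge0$ means $\sx\le\sx_*$. Where $M^2\le\ep$, $S$ is
bounded by \eqref{eq:inner}, and \eqref{eq:sound} is $-1+O(\ep)$. Elsewhere it
suffices to show that $M^2(3W-1)<W+\ep$. Suppose this fails at points
$\sx\le\sx_*$ along a sequence $\ep\to0$. Since $M\le1$ and
$W\le\frac12+O(\ep)$, at these points $M\to1$ and $W\to\frac12$. By
\eqref{eq:Mach} and \eqref{eq:inner}, $\sx^2D^\beta\to4$ and
$\frac13\le D\le C$. Hence $\sx\to2$ and $\sx^3(W-\frac13)\to\frac43$. But by
\eqref{eq:monotone} and \eqref{eq:sonic} this quantity is at most
$\sx_*^2-\frac13\sx_*^3+O(\ep)$, which is bounded away from $\frac43$ from
below because $\sx_*\in[2+\delta_0,3]$. This is a contradiction.
\end{proof}

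\subsection{Extension and the reduced system}
After decreasing $c_1$ slightly, extend the background from $\cO$ to
$\RR^4\setminus\{0\}$ as follows. The lapse, shift and spatial metric of
$\ell^{2-2\nu}g_0$ are homogeneous of degree zero. Interpolate between them and
those of Minkowski space with a cutoff invariant under dilations and rotations.
Let $u_0$ be the future unit normal to the level sets of $t$, and extend
$\rho_0$ as a positive homogeneous function.

The wave map gauge is $\Upsilon=0$, where
$\Upsilon^l=g^{ij}(\Gamma(g)-\Gamma(g_0))^l_{ij}$. Subtracting
$\nabla_{(i}\Upsilon_{j)}$ from $\Ric_{ij}$ turns \eqref{eq:EE} into equations
$g^{ij}\pa_i\pa_j\phi=h$ for the ten components of $\phi$, with $h$ a function
of the point and of $\phi,d\phi,\rho,u$. Writing $p$ for $d\phi$, we replace
each of them by
\begin{equation}\label{eq:first-order}
u^i\pa_i\phi=u^ip_i,\qquad
(u^ig^{jl}-u^jg^{il}-u^lg^{ij})\pa_ip_l=-u^jh.
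\end{equation}
The second equation is equivalent to $g^{il}\pa_ip_l=h$ and $\iota_udp=0$. So
$\cL_u(p-d\phi)=0$, and $p=d\phi$ holds if its spatial part holds initially.
With $q=(1+\ep)^{-1}\log\rho$, the Euler equations are
$$
\ep\,(uq+\dv u)=0,\qquad \nabla_uu+\ep\,(\nabla q+(uq)u)=0,
$$
in which we express derivatives of $g$ through $p$.

The principal symbol at a covector $\zeta$ is symmetric and block diagonal.
Denoting by $\perp$ the part orthogonal to $u$, its blocks are the quadratic
forms
\begin{gather*}
\zeta(u)\dot\phi^2,\qquad
\zeta(u)\big(\dot p(u)^2+|\dot p^\perp|^2\big)
-2\dot p(u)\langle\zeta^\perp,\dot p^\perp\rangle,\\
\zeta(u)\big(\ep\dot q^2+|\dot u|^2\big)+2\ep\dot q\,\zeta(\dot u),
\quad\dot u\perp u.
\end{gather*}
All these equations are invariant under scaling. In terms of \eqref{eq:Z} they
therefore take the form
\begin{equation}\label{eq:reduced}
\cE(Z):=A^i(\theta,Z)\pa_iZ-\ell^{-1}F(\theta,Z)=0,\quad
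\theta=(t,x)/\ell\in\sphere^3,
\end{equation}
with $A^i$ symmetric and $A^i,F$ smooth for small $Z$. Since
$F(\theta,0)=0$ in $\cO$, we can subtract $F(\theta,0)$ without changing the
system there. This is the reduced system; it has the solution $Z=0$.

The matrix $A^i\zeta_i$ is positive definite if $\zeta$ is $g$-timelike and
$\zeta(u)>0$. At $Z=0$, for $\xi\in\RR^3\setminus0$,
\begin{equation}\label{eq:symbol}
(A^0)^{-1}\sum_{i=1}^3A^i\xi_i=\sum_{j=1}^5\lambda_j\pi_j,
\end{equation}
with distinct real eigenvalues $\lambda_j$ and smooth projections $\pi_j$. They
correspond to the five disjoint sheets
$\zeta(u_0)=0,\ \pm\sqrt\ep|\zeta^\perp|,\ \pm|\zeta^\perp|$ of the
characteristic set, that is, to flow lines, sound rays and light rays.

For $|y|>y_\li$ the vector $V$ is spacelike, so $d|y|$ is timelike and, by (b),
$|y|$ increases along future causal curves. Thus no boundary condition is
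needed on $\cK$, and in energy estimates the lateral boundary term has the
favorable sign. In the coordinates $(s,y)$ the system is autonomous.

Outside the backward light cone we use a different time function.

\begin{lemma}\label{lemma:f}
On the complement of $\{t\le0,\ |x|\le y_\li|t|\}$ there is a smooth function
$f>0$ with $Vf=f$, $df$ timelike for $g_0$, and $u_0f>0$.
\end{lemma}

\begin{proof}
On this set $V$ is nowhere past causal, since it is spacelike for $t\le0$ and
$Vt=t$. So at each point there is a timelike covector $\omega$ in the span of
$dt,d|x|$ with $\omega(u_0)>0$ and $\omega(V)=1$; near the future axis take
$dt/t$. These conditions are convex, and a partition of unity yields such a
one-form invariant under dilations and rotations. By Cartan's formula
$\iota_Vd\omega=0$. As $\omega$ is a form in two variables it is closed, and we
define $f$ by $\omega=d\log f$.
\end{proof}

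\subsection{The red-shift}
In $t<0$ the flow lines of $u_0$ satisfy $dy/ds=X_0(y)$, with $X_0$ radial and
$DX_0(0)=\kappa_0I$. The closed three-form
$\rho_0^{1/(1+\ep)}\iota_{u_0}d\mathrm{vol}$ is homogeneous of degree
$(1+3\ep)/(1-\ep)$. Evaluating its conservation law at $y=0$ gives
\begin{equation}\label{eq:kappa0}
\kappa_0=\frac{1+3\ep}{3(1-\ep)}.
\end{equation}
Let $\eta=|t|\xi$ be dual to $y$. The bicharacteristics in each sheet,
parametrized by $s$, define an autonomous flow in $(y,\eta)$ which is
homogeneous in $\eta$.

\begin{lemma}\label{lemma:redshift}
There are $C,\kappa>0$ such that any bicharacteristic with $|y(s)|\le Y+1$ at
some $s\ge0$ satisfies $|\eta(s)|\le Ce^{-\kappa s}|\eta(0)|$.
\end{lemma}

\begin{proof}
We first find the recurrent points of the flows on the cosphere bundle. For
flow lines they lie over $y=0$, by (b), and there $d\eta/ds=-\kappa_0\eta$.

For light or sound, put $z=|y|$ and write $r^{-2}g_0$ or $r^{-2}g_\ac$ as
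$\hat g+d\omega^2$. Here $\hat g$ is a stationary metric in $(s,z)$ with
$\hat g_{ss}=-F$, where $F=F_\li$ or $F_\ac$. Let $\Delta=-\det\hat g>0$, so
$\hat g^{zz}=F/\Delta$. The momentum $\sigma$ dual to $s$ and the angular
momentum $J$ are conserved, and in an affine parameter
$$
\dot z^2=\frac{\sigma^2-J^2F}{\Delta},\qquad
\ddot z=\frac12\pa_z\Big(\frac{\sigma^2-J^2F}{\Delta}\Big).
$$
Suppose $\dot z=0$ at some point. If $J\ne0$ then $F\ge0$, so
$\ddot z=-J^2F'/2\Delta>0$. If $J=0$ then $\sigma=0$, so the covector is a null
multiple of $dz$. It then lies in the conormal bundle of $\{F=0\}$, which is
invariant. Passage through the center is also a strict minimum of $z$. Hence,
off that conormal bundle, $z$ is eventually strictly monotone along each orbit,
and no point is recurrent. On the conormal bundle,
$$
\frac{d\eta}{ds}=-\frac{F'}{2\Delta\hat g^{sz}}\,\eta.
$$
Here $F'<0$. Also $\hat g^{sz}<0$, because $ds$ is timelike, $dz$ is null, and
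both are positive on $u_0$.

So there is $\kappa>0$ such that the function $d\log|\eta|/ds$ on the cosphere
bundle is at most $-2\kappa$ at all recurrent points. An orbit segment which
ends in $|y|\le Y+1$ lies entirely there. We claim that the mean of this
function over any sufficiently long such segment is at most $-\kappa$.
Otherwise the normalized time measures of longer and longer segments accumulate
at an invariant probability measure for which the mean is at least $-\kappa$.
By Poincar\'e's theorem that measure is carried by recurrent points, a
contradiction. Segments of bounded length are absorbed in $C$.
\end{proof}

\subsection{The constraints}
Write the Hamiltonian and momentum constraints as $\Phi(d)=0$. For $k\ge4$,
$\Phi$ is a smooth map into $H^{k-1}(B;\RR^4)$.

\begin{lemma}\label{lemma:constraints}
The set $\cD^k$ is a smooth Hilbert manifold near $d_0$. Smooth elements are
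dense in its tangent space $T\cD^k=\ker D\Phi(d_0)$. There is a local
parametrization $T\cD^k\to\cD^k$, tangent to the identity, which takes smooth
elements to smooth data.
\end{lemma}

\begin{proof}
Consider variations
$\dot\gamma=\psi\gamma_0$,
$\dot\sk=\cL_X\gamma_0-\frac23(\dv X)\gamma_0$, with $\psi,X\in H^{k+1}$
vanishing on $\pa B$. On these, $D\Phi(d_0)$ is a second order system whose
principal part consists of the Laplacian and the conformal vector Laplacian. It
is strongly elliptic, hence Fredholm, with smooth kernel and cokernel
independent of $k$.

A variation of the fluid changes the energy and momentum densities by
$\dot\rho$ and $(1+\ep)\rho_0\dot u^\top$, so every smooth right side is
attained by a smooth fluid variation. Adding finitely many of these, we obtain
a bounded right inverse $\cG$ of $D\Phi(d_0)$ which is the same for all $k$.
The projection $1-\cG D\Phi(d_0)$ gives the density statement.

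The implicit function theorem gives a parametrization
$e\mapsto d_0+e+\cG h(e)$ with $h(e)=O(\|e\|^2)$. If $e$ is smooth, the pair
$(\psi,X)$ in $\cG h(e)$ solves a quasilinear elliptic Dirichlet problem with
smooth coefficients, and so is smooth.
\end{proof}

Let $\cC^k\subset H^k(B)$ be the set of small values of $Z$ at $t=-1$ for which
the spatial part of $p=d\phi$, the constraints, and $\Upsilon=0$ all hold. The
first condition is linear. On the subspace which it defines, $d$, the lapse and
shift, and $\Upsilon$ are smooth coordinates, since $\sk$ and $\Upsilon$
determine the time derivatives of $\gamma$ and of the lapse and shift. Thus
$\cC^k$ is a manifold, locally the product of $\cD^k$ with the space
$H^{k+1}(B;\RR^4)$ of lapses and shifts. Its tangent space at $0$ is
\begin{equation}\label{eq:T}
\cT^k=T\cD^k\oplus H^{k+1}(B;\RR^4).
\end{equation}
Writing $\|\cdot\|_k$ for the $H^k$ norm, we have
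\begin{equation}\label{eq:dist}
\operatorname{dist}_{H^k}(Z,\cT^k)\le C\|Z\|_k^2,\quad Z\in\cC^k.
\end{equation}

For a solution of the reduced system in $\cO$ with $p=d\phi$, the Bianchi
identity gives a homogeneous wave equation for $\Upsilon$. Its Cauchy data on a
slice vanish exactly when $\Upsilon=0$ and the constraints hold there; see
\cite{CB}. So data in $\cC^k$ yield solutions of \eqref{eq:EE} on the domain of
dependence, provided this lies in $\cO$. In particular $\cC^k$ is invariant
under the evolution in $s$ while $Z$ stays small. The same argument shows that
$\cT^k$ is invariant under the linearized evolution.

\section{Resolvent estimates}\label{section:resolvent}

The linearization of \eqref{eq:reduced} at $Z=0$ defines, on $\cK$, a strongly
continuous semigroup $T(s)=e^{sL}$ on each $H^k(B)$. Its Mellin transform in
$|t|=e^{-s}$ is the resolvent
$$
R(\sigma)=\int_0^\infty e^{-i\sigma s}T(s)\,ds=(i\sigma-L)^{-1},
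\quad\im\sigma\ll0.
$$
The continuation of $R(\sigma)$ rests on the following high frequency bound.

\begin{lemma}\label{lemma:high}
There is $C_0$ such that for all $k\ge1$ and $s\ge0$,
\begin{equation}\label{eq:high}
\|T(s)Z\|_k\le C_ke^{(C_0-\kappa k)s}\|Z\|_k+C_{k,s}\|Z\|_{k-1}.
\end{equation}
\end{lemma}

\begin{proof}
Extend $Z$ to $\RR^3$ by a fixed extension operator. We work in the coordinates
$(t,x)$ for $-1\le t\le t_*=-e^{-s}$. The linearized equation is $\cP Z=0$,
where $\cP=\pa_t+\mathcal A(t)$ and $\mathcal A$ has principal symbol $ia$,
with $a$ the matrix \eqref{eq:symbol}. On this interval all derivatives of the
coefficients are bounded, so we can use the uniform calculus $\Psi^m(\RR^3)$
with $t$ as a parameter. First derivatives of the $A^i$ and the zeroth order
terms are $O(|t|^{-1})$. The energy estimate therefore bounds the propagator
from $-1$ to $t_*$ on $L^2(\RR^3)$ by $Ce^{C's}$.

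We decouple the sheets in the usual way, as in \cite[Chapter~IX]{Ta}. Take
$\Pi_j\in\Psi^0$ with principal symbol $\pi_j$. Replacing it by
$3\Pi_j^2-2\Pi_j^3$, we can assume that $\Pi_j^2-\Pi_j\in\Psi^{-2}$. The
principal symbol $e$ of $[\cP,\Pi_j]\in\Psi^0$ then satisfies
$e=e\pi_j+\pi_je$, so it is off-diagonal with respect to $\pi_j$. As the
eigenvalues are distinct, $e=-i[a,e']$ for a symbol $e'$ of order $-1$. Adding
$\Op(e')$ to $\Pi_j$ gives
$$
[\cP,\Pi_j]\in\Psi^{-1}.
$$

Let $0\le\chi\le1$ equal $1$ near $B$ and be supported in $|y|<Y+1$. Let $b_j$
be the scalar symbol, homogeneous of degree $k$, with
$$
(\pa_t+H_{\lambda_j})b_j=0,\qquad b_j|_{t=t_*}=\chi(y)|\eta|^k.
$$
Lemma~\ref{lemma:redshift} gives $|b_j|\le C^ke^{-\kappa ks}|\xi|^k$ at $t=-1$.
Set $B_j=\Pi_j\Op(b_j)\Pi_j$. Since $\pi_j(\pa a)\pi_j=(\pa\lambda_j)\pi_j$,
the symbol of order $k$ of $[\cP,B_j]$ is
$$
\pi_j(\pa_tb_j+\{a,b_j\})\pi_j=(\pa_tb_j+H_{\lambda_j}b_j)\pi_j=0.
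$$
We apply the $L^2$ estimate to $B_jZ$, and then G\aa rding's inequality at
$t=-1$:
\begin{align*}
\|B_jZ(t_*)\|_0&\le Ce^{C's}\|B_jZ(-1)\|_0+C_{k,s}\|Z(-1)\|_{k-1}\\
&\le C_ke^{(C'-\kappa k)s}\|Z(-1)\|_k+C_{k,s}\|Z(-1)\|_{k-1}.
\end{align*}
At $t_*$ the operator $\sum_jB_j$ has principal symbol $\chi(y)|\eta|^k$, which
is elliptic on $B$ and independent of $s$. Changing variables from $x$ to $y$
multiplies the $L^2$ norm by $e^{3s/2}$. This proves \eqref{eq:high} with
$C_0=C'+\frac32$.
\end{proof}

\begin{prop}\label{prop:resolvent}
Let $\alpha>0$ lie outside a certain countable set, and let
$\kappa k>C_0+\alpha$. Then $R(\sigma)$ continues meromorphically on $H^k(B)$
to $\im\sigma\le\alpha$. It has finitely many poles there, and is uniformly
bounded for large $|\re\sigma|$. The sum $\Pi$ of the spectral projections at
these poles has finite rank and commutes with $T(s)$, the eigenvalues of $L$ on
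its range have real part greater than $-\alpha$, and
\begin{equation}\label{eq:stable}
\|T(s)(1-\Pi)Z\|_k\le Ce^{-\alpha s}\|Z\|_k.
\end{equation}
\end{prop}

\begin{proof}
The inclusion $H^k(B)\subset H^{k-1}(B)$ is compact. So by \eqref{eq:high} the
essential norm of $T(n)=T(1)^n$ is at most $C_ke^{(C_0-\kappa k)n}$, and the
essential spectral radius of $T(1)$ is at most $e^{C_0-\kappa k}<e^{-\alpha}$.
Outside that radius the spectrum consists of isolated eigenvalues of finite
multiplicity. We exclude those $\alpha$ for which $e^{-\alpha}$ is the modulus
of such an eigenvalue, for some $k$.

Let $\Pi$ be the Riesz projection of $T(1)$ for the eigenvalues of modulus
greater than $e^{-\alpha}$. It is real, has finite rank and commutes with the
semigroup. On its range $L$ is a matrix with the stated spectrum, and
$R(\sigma)$ is rational. On its kernel $T(1)$ has spectral radius less than
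$e^{-\alpha}$, so $\|T(s)\|\le Ce^{-\alpha's}$ there for some $\alpha'>\alpha$.
Hence on the kernel the integral defining $R(\sigma)$ is holomorphic and
bounded in $\im\sigma\le\alpha$.
\end{proof}

Thus $T(s)\Pi$ is the contribution of the residues when the contour of the
inverse Mellin transform is moved to $\im\sigma=\alpha$, and \eqref{eq:stable}
bounds the remainder.

\section{Asymptotics for solutions of the Einstein--Euler equations}
\label{section:asymptotics}

\subsection{The backward cone}
On $\cK$ the reduced system is $\pa_sZ=LZ+\cN(Z)$, where $\cN(0)=0$ and
\begin{equation}\label{eq:N}
\|\cN(Z)-\cN(Z')\|_k\le C(\|Z\|_{k+1}+\|Z'\|_{k+1})\|Z-Z'\|_{k+1}
\end{equation}
for $k\ge4$ and $Z,Z'$ small in $H^{k+1}$. We recover the lost derivative by
the familiar device of interpolating with a growing high norm. What matters is
that the growth rate is only linear in the number of derivatives.

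\begin{lemma}\label{lemma:crude}
There is $C_1\ge1$ such that the following holds for every $K\ge5$, with $C$
depending on $K$. Let $Z,Z'$ be solutions whose $H^K$ norms at $s=0$ are at
most $\delta$. As long as their $H^4$ norms stay below a small constant
depending on $K$, they persist in $H^K$, and $U=Z-Z'$ satisfies
$$
\|Z(s)\|_K\le C\delta e^{C_1Ks},\qquad
\|U(s)\|_{K-1}\le Ce^{C_1Ks}\big(\|U(0)\|_{K-1}+\delta\sup_{[0,s]}\|U\|_3\big).
$$
\end{lemma}

\begin{proof}
Write the system as $\pa_sZ+\hat A^i(y,Z)\pa_{y_i}Z=\hat F(y,Z)$, with
symmetrizer $A^0$, and apply $\nabla_y^K$. The terms which are linear in $Z$
and of order $K$ arise when one derivative falls on $\hat A^i(y,0)$, or none on
$\pa_Z\hat F(y,0)$. They are bounded by $C'K|\nabla^KZ|$ with $C'$ independent
of $K$. By the Moser inequalities the other terms have $L^2$ norm at most
$C_K(\|Z\|_{K-1}+\|Z\|_{C^1}\|Z\|_K)$.

Put $E_j=\int_BA^0\nabla^jZ\cdot\nabla^jZ\,dy$. We drop the boundary term,
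interpolate $\|Z\|_{K-1}$ between $E_K$ and $E_0$, and use the smallness of
$\|Z\|_{C^1}$. This gives
$$
E_K'\le C''KE_K+C_KE_0,\qquad E_0'\le C''E_0,
$$
with $C''$ independent of $K$, and the first estimate follows. The same
computation for $U$, with $K-1$ derivatives, has one further term, bounded by
$C_K(\|Z\|_K+\|Z'\|_K)\|U\|_{C^1}$. Gronwall's inequality gives the second
estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Increase $\alpha$ and $k$ so that $\alpha\ge24C_1$, $k\ge4$ and
Proposition~\ref{prop:resolvent} applies. Put $K=2k+1$. Since
$$
\|U\|_{k+1}\le C\|U\|_k^{1-1/k}\|U\|_{K-1}^{1/k},\qquad
-\alpha\Big(1-\frac1k\Big)+\frac{C_1K}k\le-\frac{5\alpha}8,
$$
we have, for any $m>0$,
\begin{equation}\label{eq:interpolation}
\|U\|_k\le me^{-\alpha s},\ \ \|U\|_{K-1}\le me^{C_1Ks}
\ \Longrightarrow\ \|U\|_{k+1}\le Cme^{-5\alpha s/8}.
\end{equation}

\emph{The family of data.} Choose an inner product on the range of $\Pi$ with
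$\langle Lv,v\rangle\ge(\alpha_1-\alpha)|v|^2$ for some $\alpha_1>0$. The
subspace $E=\Pi\cT^k$ is invariant under $L$. Let $\Pi_E$ be $\Pi$ followed by
the orthogonal projection onto $E$. By \eqref{eq:dist},
\begin{equation}\label{eq:slave}
|\Pi Z-\Pi_EZ|\le C\|Z\|_k^2,\quad Z\in\cC^k.
\end{equation}
By \eqref{eq:T} and density, there are finite dimensional spaces of smooth
elements, $E_1\subset T\cD^k$ and $E_2\subset H^{k+1}(B;\RR^4)$, such that
$\Pi E_1=\Pi\,T\cD^k$ and $\Pi:E_1\oplus E_2\to E$ is bijective. Let $\iota$ be
its inverse, and put $\cW=T\cD^K\cap\ker\Pi$, so $T\cD^K=\cW\oplus E_1$.

Let $\Theta:\cT^K\to\cC^K$ be the product of the parametrization of
Lemma~\ref{lemma:constraints} with the identity on lapse and shift. For small
$\delta$ consider the solutions with
$$
Z(0)=\Theta(w+\iota a),\quad w\in\cW,\ \|w\|_K\le\delta,\quad
a\in E,\ |a|\le2\delta.
$$
Put $v(s)=\Pi_EZ(s)$. Then $v(0)=a+O(\delta^2)$.

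\emph{The a priori bound.} We claim that as long as
$|v(s)|\le\delta e^{-\alpha s}$, the solution exists and
\begin{equation}\label{eq:bootstrap}
\|Z(s)\|_k\le C_*\delta e^{-\alpha s},
\end{equation}
for a fixed large $C_*$. Assume this with $2C_*$ in place of $C_*$.
Lemma~\ref{lemma:crude}, \eqref{eq:interpolation} and \eqref{eq:N} give
\begin{equation}\label{eq:N-decay}
\|Z(s)\|_{k+1}\le CC_*\delta e^{-5\alpha s/8},\qquad
\|\cN(Z(s))\|_k\le CC_*^2\delta^2e^{-5\alpha s/4}.
\end{equation}
Estimate $(1-\Pi)Z$ by Duhamel's formula and \eqref{eq:stable}, and $\Pi Z$ by
\eqref{eq:slave}. The result is
$\|Z(s)\|_k\le C(\delta+C_*^2\delta^2)e^{-\alpha s}$, with $C$ independent of
$C_*$. The claim follows by continuity.

\emph{Existence.} Fix $w$, and let $s_*(a)$ be the first $s\ge0$ at which
$|v(s)|\ge\delta e^{-\alpha s}$. Suppose that $s_*(a)<\infty$ for all $a$; in
particular $E\neq0$. By \eqref{eq:slave} and \eqref{eq:N-decay},
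$v'=Lv+O(\delta^2e^{-\alpha s})$ up to time $s_*$. So if equality holds at
$s_*$, then at that time
$$
\frac d{ds}\big(e^{2\alpha s}|v|^2\big)\ge2\alpha_1\delta^2-C\delta^3>0.
$$
Hence $s_*$ is continuous, and $a\mapsto v(s_*)/|v(s_*)|$ is a continuous map
from the ball $|a|\le2\delta$ to the unit sphere of $E$. On the boundary of the
ball $s_*=0$ and the map is $a/|a|+O(\delta)$, which has degree one. This
contradicts Brouwer's theorem. So for some $a=a(w)$ the bound
\eqref{eq:bootstrap} holds for all $s\ge0$.

\emph{Lipschitz dependence.} Let $Z,Z'$ correspond to $(w,a),(w',a')$ and
satisfy \eqref{eq:bootstrap} for all $s$. Set $U=Z-Z'$ and
$$
m=\|U(0)\|_K+\sup_{s\ge0}e^{\alpha s}\|U(s)\|_k.
$$
By Lemma~\ref{lemma:crude} and \eqref{eq:interpolation},
$\|U\|_{k+1}\le Cme^{-5\alpha s/8}$, and so
$$
\|\cN(Z)-\cN(Z')\|_k\le C\delta me^{-5\alpha s/4}.
$$
Since $e^{-sL}\Pi U(s)\to0$,
$$
\Pi U(s)=-\int_s^\infty e^{(s-s')L}\Pi\big(\cN(Z)-\cN(Z')\big)(s')\,ds'
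=O(\delta me^{-\alpha s}).
$$
With Duhamel's formula for $(1-\Pi)U$ this gives
$m\le C\|U(0)\|_K+C\delta m$. Therefore $|\Pi U(0)|\le C\delta\|U(0)\|_K$. On
the other hand, in $H^K$,
$$
U(0)=w-w'+\iota(a-a')+O\big(\delta(\|w-w'\|_K+|a-a'|)\big).
$$
Applying $\Pi$ we conclude that
\begin{equation}\label{eq:Lipschitz}
|a-a'|\le C\delta\|w-w'\|_K.
\end{equation}

So $a(w)$ is unique and Lipschitz, with $a(0)=0$. By uniqueness we may take
$\delta=\|w\|_K$ in \eqref{eq:bootstrap}, and in \eqref{eq:Lipschitz} with
$w'=0$; in particular $a(w)=O(\|w\|_K^2)$. Let $\cS$ be the set of geometric
data underlying $\Theta(w+\iota a(w))$. It is the graph, over a ball in $\cW$,
of the $E_1$-component of $\iota a(w)$. Smooth $w$ are dense and give smooth
data, and $\|w\|_K$ is comparable to $\|d-d_0\|$.
\end{proof}

\subsection{Propagation across the Cauchy horizon}

\begin{proof}[Proof of Proposition~\ref{prop:propagation}]
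Put $m=N+6$ and $k=m+3$, and fix $Y'\in(y_\li,Y)$. Let $\Omega$ be the
complement of $\{t<0,\ |y|<Y'\}\cup\{0\}$. On $\Omega$ the function $f$ of
Lemma~\ref{lemma:f} is comparable to $\ell$, and
\begin{equation}\label{eq:positive}
A^i(\theta,Z)\pa_if\ge c_2>0\quad\text{for small }Z.
\end{equation}
Let $Z_1$ be the given solution multiplied by a cutoff in $y$ which is $1$ for
$|y|\le Y'$ and is supported in $|y|<Y$, extended by zero. Then $G=-\cE(Z_1)$
is supported in $\cK\cap\Omega$. By \eqref{eq:cone-decay} and the equation,
$$
|(\ell\pa_x)^jG|\le C\delta\ell^{\alpha-1},\quad j\le m.
$$
We seek $Z=Z_1+U$. Extend the initial value of $Z$ from $B$ to $\RR^3$, with
fixed compact support and $H^k$ norm $O(\delta)$. This prescribes $U(-1)$,
supported in $\Omega$.

Let $G_n=\chi(nf)G$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$.
For large $n$ we solve
\begin{equation}\label{eq:approx}
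\cE(Z_1+U)-\cE(Z_1)=G_n.
\end{equation}
While $Z_1+U$ is small, future causal curves cannot leave
$\Omega\cap\{f\ge1/n\}$, so $U$ is supported there. We may therefore smooth the
coefficients in a small neighborhood of the origin, keeping $U=0$ a solution in
that neighborhood, without affecting $U$. The standard $H^m$ theory then
applies, also across $t=0$, and it suffices to prove bounds uniform in $n$.

For spatial multi-indices $|\beta|\le m$ put
$U_\beta=\ell^{|\beta|}\pa_x^\beta U$, and set
$$
I(t)=\sum_{|\beta|\le m}\int f^{-2\alpha}A^0U_\beta\cdot U_\beta\,dx.
$$
Assume that $U_\beta$ is small pointwise for $|\beta|\le m-2$. Solve
\eqref{eq:approx} for $\pa_tU$ and differentiate. In each product at most one
factor carries more than $m-2$ derivatives of $U$, so
$$
|A^i\pa_iU_\beta|\le C_m\ell^{-1}\sum_{|\beta'|\le m}|U_{\beta'}|
+C_m\sum_{j\le m}|(\ell\pa_x)^jG_n|,\qquad |\pa_iA^i|\le C_m\ell^{-1},
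$$
with $C_m$ independent of $\alpha$ and $n$. Now integrate the divergence of
$f^{-2\alpha}A^iU_\beta\cdot U_\beta$. By \eqref{eq:positive} there is $c_3>0$,
independent of $\alpha$, such that
\begin{multline*}
I'(t)+(c_3\alpha-C_m')\sum_\beta\int\ell^{-1}f^{-2\alpha}|U_\beta|^2\,dx\\
\le C\sum_{j\le m}\int\ell f^{-2\alpha}|(\ell\pa_x)^jG_n|^2\,dx
\le C_\alpha\delta^2t^2.
\end{multline*}
Choose $\alpha\ge\max(C_m'/c_3,N+2)$. Then $I\le C\delta^2$ on $[-1,t_1]$.
Sobolev's inequality on balls of radius $\ell/2$ gives
$$
|U_\beta|\le C\delta\ell^{\alpha-3/2},\quad|\beta|\le m-2.
$$
Since $U$ has bounded support, this recovers the smallness assumption when
$\delta$ is small. So the solutions of \eqref{eq:approx} exist up to $t_1$ with
these bounds, and time derivatives are estimated from the equation. A
subsequence converges in $C^N$ on compact sets as $n\to\infty$. The limit gives
a solution $Z$ of \eqref{eq:reduced} satisfying \eqref{eq:global-decay}. By
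uniqueness it equals the given solution on $\cK$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $t_1=c_1R_0$. Let $v_0$ bound $|dx/dt|$ on the causal curves of all metrics
with $\phi$ small, and take $Y>\max(y_\li,R_0+v_0(1+t_1))$. Apply
Theorem~\ref{thm:cone} with the $\alpha$ and $k$ of
Proposition~\ref{prop:propagation}, and extend the solutions to $\tilde M$. We
are free to increase $N$ and to move $c_+$ closer to $c_0$ beforehand, and to
shrink $\cS$ afterwards, so that $\delta$ is as small as we like.

Write $c=t/|x|$. For $0\le c\le c_0$ the vector $V$ is not timelike, so $u_0$
is not parallel to it and $u_0c\ne0$. Since $u_0c>0$ at $t=0$, we can assume
that $u_0c>0$ for $0\le c\le c_+$.

A past inextendible $g$-causal curve starting in $|x|\le R_0$ either reaches
$t=-1$ in the interior of $B$, or tends to the origin from $t>0$. On
$0\le c\le c_-$ the form $dc$ is uniformly timelike. So $c$ increases along
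future causal curves there, and $|d\log\ell|\le C\,dc$. A past directed curve
from a point with $t\le c_-|x|$ therefore cannot tend to the origin. This is
the first inclusion in (ii).

For the second, let $\Gamma(c,c')$ be the squared length of
$\pa_{|x|}+c'\pa_t$ for the metric $\ell^{2-2\nu}g_0$, on the cone $t=c|x|$.
Then $\Gamma(c_0,c_0)=0$. On the cone $c=c_0$, $V$ is future null and $V^\flat$
is a multiple of $dc$. The multiple is negative, as one sees by evaluating on
$u_0$. Hence $g_0(V,\pa_t)<0$, that is, $\pa_{c'}\Gamma(c_0,c_0)<0$. For $N$
large and $e>0$ small it follows that
$$
\Gamma(c_0+e,c_0+(N+1)e)\le-e.
$$
Fix a small $b>0$, and consider the radial curves
\begin{equation}\label{eq:barrier}
t=|x|(c_0+b|x|^N),\quad 0<t\le t_1,
\end{equation}
which lie in $c<c_+$. Taking $e=b|x|^N$ and using \eqref{eq:global-decay}, we
see that they are $g$-timelike when $\delta\ll b$. They issue from the origin,
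so they do not meet $\cU$. The surface which they sweep out separates
$\tilde M$, and each point of $\cU$ is joined within $\cU$ to $t=-1$. So $\cU$
lies below \eqref{eq:barrier}. This proves (ii), and shows that
$\cU\subset\cO$. Consequently $\Upsilon=0$ and \eqref{eq:EE} holds on $\cU$.

Statement (i) follows, because $\rho$ is comparable to $\ell^{-2\nu}$,
$$
\Ric_{ij}\Ric^{ij}=64\pi^2(1+3\ep^2)\rho^2,
$$
and the length element on the axis is comparable to $|t|^{\nu-1}dt$.

Let $\mathsf p$ be a point of the horizon in $|x|\le R_0$. It lies on a null
geodesic in the horizon which is past inextendible or ends at the edge
$\{-1\}\times\pa B$, by \cite[Proposition~6.5.3]{HE}. The choice of $Y$
excludes the edge, and the horizon does not meet the interior of the initial
ball. So the geodesic tends to the origin, and by (ii) it does so within
$c_-\le c\le c_+$.

Finally, consider a $g_0$-timelike radial curve which leaves the axis at
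$t=-1$ and then follows a flow line of $u_0$. Along it $|y|$ increases past
$y_\li$, after which $f$ increases. So it misses the origin, crosses $t=0$, and
reaches $c=c_+$. This compact arc, and all its images in $\tilde M$ under
dilations and rotations, are $g$-timelike for small $\delta$. Hence any point
near the origin with $c_-\le c\le c_+$ is in the chronological future of a
point of the axis with $|t|\le C\ell$. Applying this along the geodesic through
$\mathsf p$ proves (iii).
\end{proof}

\subsection{Rotation}

\begin{proof}[Proof of Theorem~\ref{thm:rotation}]
The vorticity $\varpi=d(\rho^{\ep/(1+\ep)}u^\flat)$ satisfies
$\iota_u\varpi=0$ by the Euler equations. So it is invariant under the flow of
any multiple of $u$. We first show that it vanishes somewhere if
$|Z|+|\ell\pa Z|\le\delta_1$ on a cone as in the statement.

By \eqref{eq:kappa0}, $\ep<1/9$ means that $2\kappa_0<1$. Choose
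$\kappa_1>\kappa_0$ with $2\kappa_1<1$. The flow lines satisfy $dy/ds=X(s,y)$,
where $X-X_0=O(\delta_1)$ in $C^1$. If first $y_0$ and then $\delta_1$ are
small, $|D_yX|\le\kappa_1$ for $|y|\le y_0$, and $X$ points outward at
$|y|=y_0$. Flow lines run backward from $(s,0)$ stay in this ball. Letting
$s\to\infty$, we obtain one which stays in it for all later time.

Along this line let $J_1,J_2$ solve $J'=(D_yX)J$. Then $\varpi(J_1,J_2)$ is
constant. By homogeneity and the bound on $Z$, the components
$\varpi(\pa_{y_i},\pa_{y_j})$ are $O(e^{-s})$. So the constant is
$O(e^{(2\kappa_1-1)s})$, and must be zero. Thus $\varpi=0$ on this flow line.

In a globally hyperbolic development every flow line meets the initial surface.
We may therefore take as our open set the data for which
$d(\rho^{\ep/(1+\ep)}u^\top)$ has no zero on $B$. It remains to find such data
near $d_0$.

With $z=|x|$, write $\gamma_0=a_1^2dz^2+z^2a_2^2d\omega^2$, where $a_1,a_2$ are
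smooth, even and positive. Put $\vartheta=x_1dx_2-x_2dx_1$. For a smooth even
function $h(z)$ let
$$
\sk_h=h\,(z\,dz\otimes\vartheta+\vartheta\otimes z\,dz).
$$
This tensor is smooth, trace free and orthogonal to $\sk_0$, and
$$
\dv\sk_h=\frac{\pa_z(z^5a_2^2a_1^{-1}h)}{z^4a_1a_2^2}\,\vartheta.
$$
Integrating from $z=0$, we can make this any smooth radial multiple of
$\vartheta$. For small $\mu$ take the pair $(\gamma_0,\sk_0+\mu\sk_h)$, and
solve the constraints pointwise for $(\rho,u^\top)$ by the inverse function
theorem. The resulting data depend smoothly on $\mu$, and for a suitable $h$
$$
\rho^{\ep/(1+\ep)}u^\top=\mu\vartheta+O(\mu^2)\quad\text{in }C^\infty(B).
$$
The differential of this form is $2\mu\,dx_1\wedge dx_2+O(\mu^2)$, which has no
zero for small $\mu\ne0$.
\end{proof}

As $h$ varies, the tangents at $\mu=0$ to these families form an infinite
dimensional space of smooth elements of $T\cD^K$, on which the linearized
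vorticity is injective. This space meets $\cW$ non-trivially, and
$a(w)=O(\|w\|_K^2)$. So $\cS$ contains smooth data whose vorticity is not
identically zero, as stated in Remark~\ref{rem:scope}. Their developments are
not spherically symmetric.

\end{document}
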